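\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Out}{\operatorname{out}}
\newcommand{\In}{\operatorname{in}}

\begin{document}

\title{Positive topological entropy for four-dimensional\\ standard maps with entire potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the symplectic maps of the four-torus defined by the difference equation $x_{n+1}-2x_n+x_{n-1}=\nabla V(x_n)$, where $V$ is a periodic potential on the plane. We prove that the topological entropy is positive whenever $V$ is entire and has a single global minimum, at which the Hessian has two distinct positive eigenvalues. Nothing is assumed about the size of $V$, its symmetries or its homoclinic orbits. In particular, the Froeschl\'e map has positive entropy for all positive values of its three parameters.

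When $V$ is only real analytic, we show that zero entropy forces a branch of the strong unstable curve to coincide with a branch of the strong stable curve.
\end{abstract}

\section{Introduction}

\subsection{Standard maps}

In this paper we prove the existence of chaotic motions, without any small or large parameter, for a class of symplectic maps with two degrees of freedom.

Let $\Gamma\subset\R^d$ be a lattice and let $V:\R^d\to\R$ be real analytic and $\Gamma$-periodic. The difference equation
\begin{equation}\label{eq:EL}
x_{n+1}-2x_n+x_{n-1}=\nabla V(x_n)
\end{equation}
defines the symplectic diffeomorphism $f(x,y)=(y,\,2y-x+\nabla V(y))$ of $(\R^d/\Gamma)^2$. We call $V$ \emph{entire} if it extends holomorphically to $\C^d$, as trigonometric polynomials do. One expects nonconstant entire potentials to give positive topological entropy $\htop(f)$, whatever their size. For $d=1$ this is well understood. For $d\ge2$ it was, to our knowledge, open even for the Froeschl\'e map.

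We will prove it for $d=2$ under the following hypothesis.
\begin{itemize}
\item[(H)] $V$ attains its minimum at exactly one point of $\R^2/\Gamma$, and the Hessian at that point has two distinct positive eigenvalues.
\end{itemize}

\begin{remark}
If $V$ satisfies (H), so does $kV$ for every $k>0$. Moreover, (H) is open and dense among the trigonometric polynomials whose frequencies lie in a given finite set containing a basis $\xi_1,\xi_2$ of the dual lattice. For density, add $\sum_j\eps_j(1-\cos\xi_j\cdot(x-x_0))$, where $x_0$ is a minimum point.
\end{remark}

\subsection{Some examples and earlier results}

\subsubsection{The Chirikov map}
Ushiki \cite{Ush80} proved that an entire diffeomorphism of the plane has no saddle connection. For $d=1$ the separatrices therefore split, and horseshoes follow by planar arguments. See \cite{Fon90,Oli24} for the Chirikov map $V=-k\cos x$.

\subsubsection{The Froeschl\'e map}
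The basic model with $d=2$ was introduced in \cite{Fro72}. Its potential is
\begin{equation}\label{eq:fro}
V(x_1,x_2)=-k_1\cos x_1-k_2\cos x_2-k_3\cos(x_1+x_2).
\end{equation}
Homoclinic orbits of such maps can be found by minimization \cite{Tab95}. Going further has required a large potential \cite{MM92}, proximity to an integrable or uncoupled map \cite{DR97,HNK99}, or an isolation hypothesis on the homoclinic orbits \cite{Bol00}. Corollary~\ref{cor:fro} covers all $k_1,k_2,k_3>0$.

\subsubsection{Frenkel--Kontorova chains and sliding kinks}
Equation \eqref{eq:EL} also describes equilibria of a chain of particles, where homoclinic orbits are called kinks. A kink may \emph{slide}, that is, deform through kinks into a shift of itself. For $d=1$ this means a saddle connection. For $d=2$ it need only mean that two invariant surfaces meet along a curve, and Ushiki's theorem does not forbid that. We will not rule out sliding. Instead, we show that zero entropy forces some sliding kink into the \emph{strong} invariant curves, to which Ushiki's argument applies.

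\subsubsection{Flows with two degrees of freedom}
For flows, chaos near homoclinic loops to a saddle depends on the sides from which the loops approach it \cite{TS89,BB98,BR98}. We use a discrete version of that sign condition. For twist maps of the annulus and Lagrangian flows on the two-torus, zero entropy also implies that minimizers leave no gaps \cite{Ang92,Sch13}. Those proofs use an ordering of minimizers that is not available for sequences in the plane. We replace it with a penalized variational problem.

\subsection{Organization of the paper}

Section~\ref{sec:setup} introduces the variational setting, and Section~\ref{sec:local} studies orbits near the fixed point. The Main Theorem is stated in Subsection~\ref{sec:state}. In the rest of Section~\ref{sec:main} we reduce it to a statement on real analytic potentials and give two criteria for positive entropy.

We then assume that the entropy is zero and study a convex set $Q$ of cohomology classes. Its corners are treated in Section~\ref{sec:cal} and its smooth points in Section~\ref{sec:smooth}. In Section~\ref{sec:proof} we deduce that $Q$ is a polygon, and that one of its sides yields a connection between the strong curves.

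\section{General setup}\label{sec:setup}

From now on $d=2$ and $V$ is real analytic and satisfies (H). We normalize it so that $V\ge0$ and $V^{-1}(0)=\Gamma$. The letter $C$ denotes various constants.

\subsection{Chains, paths and routes}

A \emph{chain} is a finite sequence of points of $\R^2$, called sites. Its \emph{action} $A$ is the sum over its steps of
\[
h(x,y)=\tfrac12|x-y|^2+\tfrac12V(x)+\tfrac12V(y).
\]
Its displacement $\Delta$ is the last site minus the first. Its \emph{polygon} is the curve obtained by linear interpolation.

Fix a small open disk $B$ centered at $0$ such that $V$ is uniformly convex on $2\bar B$ and the disks $2\bar B+m$, $m\in\Gamma$, are disjoint. A step is \emph{active} unless both of its ends lie in the same disk $B+m$. There is $a_0>0$ such that active steps satisfy $h(x,y)\ge a_0(1+|x-y|)$. Hence every chain $\gamma$ satisfies
\begin{equation}\label{eq:diam}
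\operatorname{diam}\gamma\le C(A(\gamma)+1).
\end{equation}

A \emph{path} is a sequence $(x_n)_{n\in\Z}$ of finite action. It converges to lattice points at both ends. The paths from $0$ to $m$, said to be of \emph{class} $m$, form an affine space $H(m)$ over $\ell^2$, on which the shift $(\sigma x)_n=x_{n+1}$ acts. A \emph{kink} is a nonconstant path that solves \eqref{eq:EL}.

\begin{defi}[Route]
A piece is a path with an active step. A route is a finite list of pieces, each starting at the lattice point where the previous one ends. These lattice points are its junctions.
\end{defi}

The following compactness statement is proved in Appendix~\ref{sec:app}.

\begin{lemm}\label{lem:split}
Let $\gamma_j$ be routes from $0$ to $m$ with bounded action. There are a subsequence and a route $\gamma$ from $0$ to $m$, whose pieces are pointwise limits of shifted pieces of $\gamma_j$, such that:
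\begin{enumerate}
\item $A(\gamma)\le\lim A(\gamma_j)$, and $\gamma$ has at least as many pieces as $\gamma_j$.
\item If $q\in\Gamma$ is not on the polygon of $\gamma$, then for large $j$ the polygons of $\gamma_j$ and $\gamma$ are homotopic in $\R^2\setminus\{q\}$.
\item If $\gamma$ has one piece and $A(\gamma)=\lim A(\gamma_j)$, then shifts of $\gamma_j$ converge to $\gamma$ in $H(m)$.
\end{enumerate}
\end{lemm}

\subsection{Families of kinks}

\begin{defi}[Family]
A family is a set $K=\bigcup_j\sigma^jK_0\subset H(m)$ of nonconstant paths, with $K_0$ compact and nonempty, such that:
\begin{enumerate}
\item $A$ takes a constant value $A(K)$ on $K$, and $A>A(K)$ on the rest of a neighborhood of $K$.
\item $K/\sigma$ is connected.
\end{enumerate}
The family slides if some $y\in K$ is joined within $K$ to $\sigma^jy$ for some $j>0$.
\end{defi}

The function $A$ is analytic on $H(m)$, and its Hessian is a compact perturbation of an invertible operator. By Lyapunov--Schmidt reduction, its critical set is locally a finite-dimensional analytic set. This set is therefore locally path connected, and $A$ is locally constant on it. It follows that a family is open and closed in the critical set, and that distinct families are disjoint. A set satisfying all the conditions except connectedness is a finite union of families. If $K$ does not slide, we can take for $K_0$ a path component of $K$, which is then open in $K$.

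We identify paths that differ by a lattice translation when we say that a piece belongs to a family. Let $d(m)$ be the infimum of the action of the routes from $0$ to $m$.

\begin{lemm}\label{lem:min}
For $m\ne0$, the value $d(m)$ is attained by a route all of whose pieces belong to families.
\end{lemm}
\begin{proof}
Minimizing routes exist by Lemma~\ref{lem:split}. Take one with the largest number of pieces. Each piece minimizes $A$ in its class. The minimizers in that class form a compact set modulo $\sigma$, since otherwise Lemma~\ref{lem:split} would give a minimizing route with more pieces.
\end{proof}

\section{Local analysis}\label{sec:local}

\subsection{The stable manifold and the strong curve}

Let $e_1,e_2$ be orthonormal eigenvectors of $D^2V(0)$, with eigenvalues $\lambda+\lambda^{-1}-2$ and $\mu+\mu^{-1}-2$, where $0<\mu<\lambda<1$. We shrink $B$ if necessary. By the stable manifold theorem, the solutions of \eqref{eq:EL} that stay in $\bar B$ for $n\ge0$ are the sequences $T^nu$, where $T$ is an analytic contraction with $DT(0)=\operatorname{diag}(\lambda,\mu)$. Uniformly on $\bar B$,
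\begin{equation}\label{eq:alpha}
T^nu=\lambda^n\big(\alpha(u)e_1+o(1)\big),
\end{equation}
where $\alpha$ is analytic, $\alpha\circ T=\lambda\alpha$ and $\nabla\alpha(0)=e_1$.

The characteristic roots of \eqref{eq:EL} at $0$ are $\lambda^{\pm1},\mu^{\pm1}$, so no power $\mu^k$ with $k\ge2$ is a root. For such a non-resonant stable root, the parameterization theorem \cite[Theorem 4.1]{LL12} gives a unique analytic germ $P$ with $P(0)=0$, $P'(0)=e_2$ and
\begin{equation}\label{eq:P}
P(z/\mu)-2P(z)+P(\mu z)=\nabla V(P(z)).
\end{equation}
This equation extends $P$ to $\R$, and to $\C$ if $V$ is entire. By \eqref{eq:alpha}, $P$ parameterizes the curve $\{\alpha=0\}$ near $0$.

\subsection{Passages near the fixed point}

Let $S(u)$ be the action of $(T^nu)_{n\ge0}$. For $u,v\in\bar B$, let $h_L(u,v)$ be the least action of a chain of $L$ steps from $u$ to $v$ in $2\bar B$. Radial projection shows that the minimizer stays in the disk of radius $\max(|u|,|v|)$. In particular it solves \eqref{eq:EL}.

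\begin{lemm}\label{lem:pass}
Uniformly in $u,v\in\bar B$, as $L\to\infty$,
\[
I_L(u,v):=h_L(u,v)-S(u)-S(v)=-(\lambda^{-1}-\lambda)\lambda^L\big(\alpha(u)\alpha(v)+o(1)\big),
\]
and the minimizer is $T^nu+T^{L-n}v+O(\sqrt L\lambda^L)$.
\end{lemm}
\begin{proof}
Put $p_n=T^nu$ and $q_n=T^{L-n}v$, except that $p_L=q_0=0$. The chain $p+q$ solves \eqref{eq:EL} up to $O(\lambda^L)$ at each site. By uniform convexity, it is within $O(\sqrt L\lambda^L)$ of the minimizer and its action is $h_L+O(L\lambda^{2L})$.

Let $l=\lfloor L/2\rfloor$. We have $V(p+q)=V(p)+\nabla V(p)\cdot q+V(q)+O(|p||q|^2)$. After summation by parts, the action of $p+q$ on $[0,l]$ is therefore
\[
S(u)-S(p_l)-\nabla S(p_l)\cdot q_l+S(q_l)+O(\lambda^{3L/2}).
\]
We add the symmetric expression for $[l,L]$. The result follows from \eqref{eq:alpha} and $D^2S(0)e_1=\frac12(\lambda^{-1}-\lambda)e_1$.
\end{proof}

\subsection{Continua of rays}

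A \emph{ray} is a nonconstant solution $(x_n)_{n\in\Z}$ with $x_n\to0$ as $n\to-\infty$. The space of rays modulo $\sigma$ is the torus $N=(B\setminus\{0\})/T$. The sign of $\alpha$ is well defined on $N$. It vanishes on two \emph{strong circles}, formed by the rays $P(\mu^{-n}z)$ with $z>0$ and with $z<0$. These circles bound the two annuli $\{\alpha\ge0\}$ and $\{\alpha\le0\}$.

A loop in $N$ is \emph{essential} if its lifts to the space of rays are not closed. A continuum in $N$ is \emph{essential} if each of its neighborhoods contains an essential loop. Hausdorff limits of essential continua are essential. An essential continuum on which $\alpha\equiv0$ is a whole strong circle.

A family $K\subset H(m)$ determines two continua in $N$. We write $\Out(K)$ for the classes of its members $y$, and $\In(K)$ for those of the reversed kinks $(y_{-n}-m)_n$. If $K$ slides, both are essential.

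\begin{defi}
A continuum in $N$ is definite if $\alpha$ does not vanish on it. It is marginal if it is essential and $\alpha$ has a zero on it but does not take both signs. Two continua $X,X'$ are compatible if $\alpha(x)\alpha(x')\le0$ for all $x\in X$ and $x'\in X'$.
\end{defi}

\begin{lemm}\label{lem:marg}
\emph{(a)} If two essential continua are compatible, then either one is marginal, or both are definite and have opposite signs.

\emph{(b)} Among pairwise disjoint continua, at most four are marginal.
\end{lemm}
\begin{proof}
(a) If $\alpha\equiv0$ on one of them, it is marginal. Otherwise compatibility prevents $\alpha$ from taking both signs on either.

(b) It suffices to exclude two disjoint essential continua that lie in the same closed annulus and meet the same boundary circle $\Sigma$. Take disjoint connected neighborhoods $O,O'$ of them, open in the annulus. Retracting collars onto the annulus, we see that $O$ and $O'$ contain noncontractible loops. So they contain simple closed curves $\gamma,\gamma'$ in the interior that separate the boundary circles. Since $O'$ meets $\Sigma$ and misses $\gamma$, the curve $\gamma'$ lies between $\Sigma$ and $\gamma$. By symmetry $\gamma$ lies between $\Sigma$ and $\gamma'$, which is absurd.
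\end{proof}

\section{Positivity of the entropy}\label{sec:main}

\subsection{Statement of the Main Theorem}\label{sec:state}

\begin{theo}\label{thm:main}
If $V:\R^2\to\R$ is $\Gamma$-periodic, entire and satisfies \emph{(H)}, then $\htop(f)>0$.
\end{theo}

We will deduce this from the following result.

\begin{theo}\label{thm:rigid}
Let $V:\R^2\to\R$ be $\Gamma$-periodic, real analytic and satisfy \emph{(H)}. If $\htop(f)=0$, there is a family $K$ of class $m\ne0$ such that $\Out(K)$ and $\In(K)$ are strong circles.
\end{theo}

\begin{remark}
Theorem~\ref{thm:main} is false for real analytic potentials. Products of two of the integrable maps of Suris \cite{Sur89} provide counterexamples.
\end{remark}

\begin{coro}\label{cor:fro}
The Froeschl\'e map \eqref{eq:fro} has positive topological entropy if $k_1k_2k_3>0$. The same holds if $k_1k_2k_3<0$ and one of the numbers $1/|k_j|$ exceeds the sum of the other two.
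\end{coro}
\begin{proof}
Translating the variables by $\pi$, we can assume $k_1,k_2>0$. If $k_3>0$, the origin is the only minimum point and it is nondegenerate. If $k_3<0$, then up to an additive constant
\[
V=\tfrac12|k_1k_2k_3|\,\big|e^{ix_1}/k_2+e^{-ix_2}/k_1+1/k_3\big|^2 .
\]
Suppose the lengths of the three terms satisfy $l_3>l_1+l_2$. The minimum is attained only when the two shorter terms are opposite to the longest. The Hessian determinant there is a positive multiple of $l_3-l_1-l_2$. In both cases the Hessian has off-diagonal entry $\pm k_3\neq0$, so its eigenvalues are distinct.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:rigid}}

This step is Ushiki's theorem \cite{Ush80} for the strong curves. We include a short proof. Suppose that $\htop(f)=0$, and let $m$ be as in Theorem~\ref{thm:rigid}. Since $P$ is entire,
\[
E=\{(z,w)\in\C^2: P(\mu^{-n}z)=m+P(\mu^nw)\text{ for }n=0,1\}
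\]
is a closed analytic set. It is uncountable, so the union $E'$ of its components of positive dimension is nonempty.

By \eqref{eq:P}, the equations defining $E$ hold for all $n\in\Z$. Thus $z$ determines $w$, and $E$ is invariant under $(z,w)\mapsto(z/\mu,\mu w)$. Since $E$ misses a neighborhood of $(0,0)$, this invariance shows that $|zw|$ is bounded away from zero on $E$.

Hence $E'$ is the graph of a holomorphic function $w$ on an open set $\Omega\subset\C^*$. As $E'$ is closed, $w\to\infty$ at $\partial\Omega$. Define $g=1/(zw)$ on $\Omega$ and $g=0$ on $\C^*\setminus\Omega$. This function is bounded, continuous, and holomorphic off its zeros. By Rad\'o's theorem it is holomorphic on $\C^*$, so it is a nonzero constant $1/\kappa$. Then $P(z)=m+P(\kappa/z)$ on $\C^*$, and $P$ is bounded. This contradicts Liouville's theorem. \qed

\subsection{Two sources of entropy}

Consider the directed graph with vertices $+$ and $-$ whose edges are the families $K$ with $\Out(K)$ and $\In(K)$ definite. The edge $K$ goes from minus the sign of $\Out(K)$ to the sign of $\In(K)$. An edge is \emph{recurrent} if it lies on a closed walk. The next proof is a multibump construction in the manner of \cite{Ser93,BR98,Bol00}.

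\begin{prop}\label{prop:glue}
If $\htop(f)=0$, then:
\emph{(a)} every family slides;
\emph{(b)} only finitely many edges are recurrent.
\end{prop}
\begin{proof}
If (a) fails, we use one family $K$ with $K_0$ open in $K$, and put $K^1=\dots=K^n=K$. If (b) fails, two distinct recurrent edges have the same initial and final vertices. We then fix at most three edges that form at least $2^{\lfloor n/2\rfloor}$ walks $K^1,\dots,K^n$ for every $n$.

Choose $n_0$ so that, for $|k|\ge n_0$, the sites $y_k$ of members of each $K_0$ differ from their limits by elements of $\frac14B$. A \emph{window} of type $K$ is a chain $(w_k)_{|k|\le n_0}$ at uniform distance at most $\rho$ from a member of $K_0$. Let $\hat w$ be $w$ completed by its two stable tails, and put $D(w)=A(\hat w)-A(K)$. For small $\rho$ we have $D\ge0$, with equality only if $\hat w\in K$. By compactness, such $\hat w$ lie in $\sigma^jK_0$ with $|j|\le j_0$ for a fixed $j_0$. In case (a) we have $j_0=0$.

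Consider the paths made of translated windows $w^1,\dots,w^n$ of types $K^1,\dots,K^n$, with stable tails at both ends. Consecutive windows are joined by passages of $L_i\ge L$ steps in the appropriate translate of $\bar B$. With optimal passages, the action is
\[
\sum A(K^i)+\sum D(w^i)+\sum I_{L_i}.
\]
In case (a) we prescribe each $L_i\in\{L,2L\}$ and minimize $A$. In case (b) we leave the $L_i\ge L$ free and minimize $A+\nu\sum L_i$, with $\nu>0$ chosen below.

Let $\eps_L=\sup_{L'\ge L}\sup|I_{L'}|$, so that $\eps_L\to0$. Replacing $w^i$ by a window with $D=0$ gives $D(w^i)\le4\eps_L$. So, for large $L$, each $\hat w^i$ is as close as we wish to some $\sigma^jK^i_0$ with $|j|\le j_0$. By Lemma~\ref{lem:pass}, the adjacent passages begin close to the tails of $\hat w^i$.

In case (b), $\alpha$ has opposite signs at the two ends of each passage, provided $\rho$ is small. By Lemma~\ref{lem:pass}, once $L$ is large there is $b>0$ such that $I_{L_i}\ge b$ whenever $L_i\le L+j_0$. Choose $L'>L$ with $\eps_{L'}<b/2$, and take $\nu<b/(2L')$. Comparison with a passage of length $L'$ gives $L_i>L+j_0$. Comparison with one of length $L$ gives $L_i\le L+2\eps_L/\nu$.

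For $1<i<n$, we may therefore move the time interval of the $i$-th window by up to $j_0$. This changes neither the path nor $\sum L_i$. For a suitable move, the constraints at the sites of the original window are strict. Hence \eqref{eq:EL} holds between the first and last windows.

The resulting orbit segments have length $O(n)$. Each is uniformly close to a succession of members of $K^2,\dots,K^{n-1}$, separated by long rests at $\Gamma$. Distinct families and the fixed point are at positive uniform distance from one another modulo $\Gamma$. So different walks in case (b), and different choices of the $L_i$ in case (a), give exponentially many separated segments. Thus $\htop(f)>0$.
\end{proof}

\section{Calibrated orbits}\label{sec:cal}

From here to the end of Section~\ref{sec:proof} we assume that $\htop(f)=0$.

\subsection{The convex set $Q$}

We recall some notions of Mather and weak KAM theory; see \cite{Zav23}. Let $Q$ be the set of $c\in\R^2$ such that $A\ge c\cdot\Delta$ for every chain with $\Delta\in\Gamma$. It is compact, convex and symmetric. By \eqref{eq:diam}, it contains $0$ in its interior. A vector $r\ne0$ is \emph{normal} at $c\in Q$ if $c\cdot r\ge c'\cdot r$ for all $c'\in Q$. A boundary point is \emph{smooth} if it has one normal direction, and is a \emph{corner} otherwise.

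For $c\in Q$ define
\[
U(x)=\inf\{c\cdot v+A(\gamma): v\in\Gamma,\ \gamma\text{ a chain from }v\text{ to }x\}.
\]
Then $U(x)-c\cdot x$ is periodic, bounded and zero on $\Gamma$. Also $U(y)=\inf_x(U(x)+h(x,y))$, so $U$ is continuous. The \emph{excess} of a chain from $x$ to $y$ is $\tilde A=A-U(y)+U(x)$. It is nonnegative and additive. A sequence is \emph{calibrated} by $c$ if all its steps have zero excess. Calibrated chains minimize the action, so they solve \eqref{eq:EL}. A kink of class $m$ is calibrated exactly when $A=c\cdot m$, and then $m$ is normal at $c$.

Chains with $\tilde A\le1$ have bounded steps and satisfy $A=c\cdot\Delta+O(1)$. All chains satisfy $A\ge c'\cdot\Delta-C$ for $c'\in Q$. Therefore:
\begin{equation}\label{eq:normal}
\text{if $\tilde A\le1$ and $A\to\infty$, every limit point of $\Delta/A$ is normal at $c$.}
\end{equation}

Let $X(c)\subset N$ be the compact set of rays calibrated by $c$.

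\begin{lemm}\label{lem:cal}
\emph{(a)} Two steps $(x,x')$, $(z,z')$ calibrated by $c$ satisfy $(x-z)\cdot(x'-z')\ge0$. Two sequences calibrated by $c$ that share an interior site are parts of the same solution.

\emph{(b)} If $X(c)$ meets $X(c')$, then $c$ and $c'$ have a common normal.

\emph{(c)} If families $K,K'$ are calibrated by $c$, then $\In(K)$ and $\Out(K')$ are compatible.
\end{lemm}
\begin{proof}
(a) The inequality says that $h(x,z')+h(z,x')\ge h(x,x')+h(z,z')$, which holds because excess is nonnegative. If we splice the two sequences at the common site, the result is calibrated and so solves \eqref{eq:EL}.

(b) If a common ray has infinite action, use \eqref{eq:normal}. Otherwise it is a kink, and its class is a common normal.

(c) If not, Lemma~\ref{lem:pass} gives a path of class $m+m'$ with action less than $A(K)+A(K')=c\cdot(m+m')$, contradicting $c\in Q$.
\end{proof}

Constant sequences at lattice points are calibrated. By (a), the polygon of a nonconstant calibrated solution therefore meets $\Gamma$ only at its limit points.

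\begin{lemm}\label{lem:block}
Let $r$ be normal at $c$, let $\phi$ be a linear form with $\phi(r)\le0$, and let $\theta>0$ and $\ell\ge1$. There are chains of arbitrarily small excess with $\ell\le A\le\ell+C$ and $\phi(\Delta)\le\theta A$. Here $C$ depends only on $c$.
\end{lemm}
\begin{proof}
For $\eps>0$ we have $c+\eps(\theta c-\phi)\notin Q$. So some chain with $\Delta\in\Gamma$ satisfies $\tilde A+\eps\phi(\Delta)<\eps\theta A$. Repeat this chain periodically and cut it into blocks, ending each block as soon as its action reaches $\ell$. By additivity, some block satisfies the same inequality. By \eqref{eq:diam}, its excess is $O(\eps A)$. Steps with $h\ge C$ have excess at least $h/2$, so for small $\eps$ its last step has $h<C$.
\end{proof}

\begin{lemm}\label{lem:ess}
For every $c\in\partial Q$, the set $X(c)$ contains an essential continuum.
\end{lemm}
\begin{proof}
Put $e(m)=d(m)-c\cdot m\ge0$. By Lemma~\ref{lem:block}, $e_*=\liminf_{|m|\to\infty}e(m)$ is finite. Take $|m_j|\to\infty$ with $e(m_j)\to e_*$. Let $K_j$ be the family of the first piece of the route given by Lemma~\ref{lem:min}. It slides, so a Hausdorff limit of the $\Out(K_j)$ is essential.

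Suppose that a ray $x$ in this limit is not calibrated. Then there are $n\in\Z$, $\eta>0$ and a chain $\gamma$ from some $v\in\Gamma$ to $x_n$ with
\begin{equation}\label{eq:better}
c\cdot v+A(\gamma)<A\big(x|_{(-\infty,n]}\big)-2\eta .
\end{equation}
Use as first piece a member of $K_j$ close to $x$, and replace its beginning by $\gamma$, with the last site adjusted. This gives $e(m_j-v)\le e(m_j)-\eta$ for large $j$, contradicting the definition of $e_*$.
\end{proof}

\subsection{Corners}

The polygons of two calibrated orbits can cross. The next lemma shows that sliding prevents a net crossing.

\begin{lemm}\label{lem:cross}
Let $X\subset X(c)$ be an essential continuum that either contains no kink or equals $\Out(K)$ for a family $K$. Let $z$ be a calibrated chain whose endpoints lie on no closed polygon of a ray of $X$. Then the polygon of $z$ has intersection number zero with that of each ray of $X$.
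\end{lemm}
\begin{proof}
Let $x$ be a ray of $X$, parameterize both polygons by time, and put $G(s,t)=x(s)-z(t)$. By Lemma~\ref{lem:cal}(a) and the hypothesis on endpoints, $x$ and $z$ share no site. The inequality in the same lemma then shows that $G\ne0$ on the lines $s-t\in\Z$.

The zeros of $G$ avoid the two extreme values of $t$. They stay in a compact set, locally uniformly in $x$. Indeed, the polygon of $z$ misses the limit points of $x$. Moreover, if $X$ contains no kink then $U(x_n)$ increases to $+\infty$.

So the degree $d_k(x)$ of $G$ on the strip $k<s-t<k+1$ is locally constant in $x$, and vanishes for large $|k|$. The intersection number $\sum_kd_k$ is constant on $X$. The locally constant function $\sum_kk\,d_k(x)$ changes by $\pm\sum_kd_k$ under the shift. If $\sum_kd_k\neq0$, a level set of this function is a continuous lift of $X$ to the space of rays. Such a lift extends to a neighborhood of $X$, which is impossible since $X$ is essential.
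\end{proof}

We call $t(x)=c\cdot x$ the \emph{level} of $x$, and picture it as increasing upwards. Given a curve and a point $q$ not on it, let $\omega(q)$ be the signed number of upward crossings of the level half-line to the left of $q$.

\begin{prop}\label{prop:corner}
At a corner $c$, each of the two extreme normal directions is the direction of the class of a kink calibrated by $c$.
\end{prop}
\begin{proof}
Let $r,r'$ be the extreme normals, scaled to have level $1$.

\emph{Step 1. If $r$ is not the direction of a calibrated kink, there are calibrated chains with $A\to\infty$ and $\Delta/A\to r$.}
Take $\phi$ with $\phi(r)=0<\phi(r')$. If the claim fails, \eqref{eq:normal} gives $R,\eta>0$ such that $\phi(\Delta)\ge\eta A$ for all calibrated chains with $A\ge R$. After decreasing $\eta$, this also holds for all calibrated kinks, since those with $A\le R$ have finitely many classes.

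Apply Lemma~\ref{lem:block} with $\theta=\eta/2$, let the excess tend to zero, and pass to the limit as in Appendix~\ref{sec:app}. We get a string of calibrated sequences, all of them kinks except perhaps the first and the last. Its action is $\ell+O(1)$. Summing over the string gives $\eta\ell-C\le\phi(\Delta)\le\eta\ell/2+C$, which is false for large $\ell$.

\emph{Step 2. There is a calibrated kink.}
Suppose not, and take $X$ from Lemma~\ref{lem:ess}. Fix one of its rays, and let $\xi(t)$ be a point of its polygon at level $t>0$. By \eqref{eq:diam}, a calibrated polygon meets a slab of levels of bounded width in a set of bounded diameter. So $\omega=0$ far enough to the left of $\xi(t)$ and $\omega=1$ far enough to the right, uniformly in $t$. For each $q\in\Gamma$ of positive level, $\omega(q)$ is constant on $X$, because no ray of $X$ meets $q$. Hence all rays of $X$ cross each positive level $t$ within a bounded distance of $\xi(t)$.

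Let $z$ be a calibrated chain with displacement $\Delta$. For all large $t$ we must have
\[
|\xi(t+c\cdot\Delta)-\xi(t)-\Delta|\le C,
\]
with $C$ independent of $z$. Otherwise a lattice translate of $z$ would go from one side of all these rays to the other, contrary to Lemma~\ref{lem:cross}. By Step 1, $\xi(t)/t$ then converges both to $r$ and to $r'$, a contradiction.

\emph{Step 3.} By Step 2 and Lemma~\ref{lem:min} there is a calibrated family $K$, of some class $m$. The translates of $y\in K$ by $\Z m$ form a curve within a bounded distance of $\R m$. Suppose $r$ is not the direction of a calibrated kink. Then $r$ is not parallel to $m$. By Step 1, some calibrated chain has its endpoints far from $\R m$ and on opposite sides. It has nonzero intersection number with a translate of $y$, contrary to Lemma~\ref{lem:cross}. The same argument applies to $r'$.
\end{proof}

\section{Smooth points}\label{sec:smooth}

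A direction is \emph{irrational} if it is not parallel to a nonzero lattice vector.

\begin{prop}\label{prop:smooth}
Only finitely many irrational directions are normal at smooth points of $\partial Q$.
\end{prop}

Suppose the contrary. Smooth points with different normals have disjoint sets $X(c)$. By Lemma~\ref{lem:marg}(b) and Proposition~\ref{prop:glue}(b), we can fix a smooth point $c$ with irrational normal and the following property.
\begin{itemize}
\item[(R)] Neither $X(c)$ nor $X(-c)$ contains a marginal continuum, and $X(c)$ does not contain $\Out(K)$ for any recurrent edge $K$.
\end{itemize}
We will find orbits that pass a long sequence of lattice points on prescribed sides. There will be too many of them for zero entropy.

\subsection{A penalized action}

The data are $p,\bar m\in\Gamma$, an integer $n$, a set $I_0\subset\{0,\dots,n-1\}$ and integers $\tau_i$ for $i\in I_0$.

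\begin{defi}[Marked route]
A marked route consists of a route from $0$ to an arbitrary $m\in\Gamma$, a set $I\subset I_0$, and offsets $u_0,\dots,u_{n-1}\in\Gamma$. The marks $q_i=p+i\bar m+u_i$, $i\in I$, must satisfy:
\begin{enumerate}
\item $0<t(q_i)<t(m)$, and $t(q_j)\ge t(q_i)+1$ for $j>i$.
\item Either $q_i$ lies on the polygon of the route, or $\omega(q_i)=\tau_i$.
\end{enumerate}
\end{defi}

Let $0<\eps\le\beta\le1$ and $\beta'=\eps a_0/2$. For a marked route with $k$ pieces, put $u_{-1}=0$ and
\[
\Pi=n-|I|+\sum_i|u_i-u_{i-1}|,\qquad J=(1+\eps)A-c\cdot m+\beta\Pi-\beta'k .
\]
Since $A\ge c\cdot m$ and $A\ge ka_0$,
\begin{equation}\label{eq:coer}
J\ge\tfrac12\eps A+\beta\Pi .
\end{equation}
By Lemma~\ref{lem:split}, $J$ attains its minimum. Below, a \emph{minimizer} is a marked route with $I\ne\emptyset$ that attains it.

We will use the following surgery. Replace a portion of the route by another, and translate the part that follows by $v\in\Gamma$. Suppose that both portions lie in the slab $|t-t_0|\le R$, that the preceding part lies below level $t_0+R$, and that the following part lay above level $t_0-R$. Put $R'=R+|t(v)|+1$. Keep the marks below level $t_0-R'$, translate by $v$ those above $t_0+R'$, and drop the others. Both conditions on marks persist, and
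\begin{equation}\label{eq:surg}
\Pi\text{ increases by at most }C(R+|v|+1).
\end{equation}
Any path left without an active step is discarded. We may cut at any point of the polygon, since making it a site increases $A$ by at most $\max V$.

The \emph{core} of a piece is the part of its polygon between the first exit from its initial disk and the last entrance into its final disk.

\begin{lemm}\label{lem:struct}
Every minimizer has the following properties.
\begin{enumerate}
\item[(a)] The cores stay at distance at least $\delta=\delta(\eps)>0$ from $\Gamma$.
\item[(b)] Each piece belongs to a family. Replacing the pieces by any members of their families gives a minimizer.
\item[(c)] If $\beta$ is small, then $t(y)\ge t(x)-C$ whenever $x$ precedes $y$ on the polygon. Neither $C$ nor the bound on $\beta$ depends on $\eps$ or on the data.
\end{enumerate}
\end{lemm}
\begin{proof}
(a) Let a point $y$ of a core be within $\delta$ of $q\in\Gamma$. Insert the sites $y,q,y$ and split the path at $q$. Both parts are pieces and the marks remain valid. The action grows by $O(\delta^2)$, while $k$ grows by one. This lowers $J$ if $\delta$ is small.

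(b) No piece lies in a closed disk $\bar B+q$, since deleting it would lower $J$. By (a), the only marks on the polygon are junctions. So any path $\ell^2$-close to a given piece can be substituted for it.

Let $K^*$ be the set of paths whose substitution for this piece gives a minimizer. By what we just said, $A$ is constant on $K^*$ and larger on the rest of a neighborhood. The set $K^*$ is compact modulo $\sigma$ by Lemma~\ref{lem:split}, because a limit with more pieces or less action would lower $J$. Thus $K^*$ is a finite union of families. By (a), the polygons of its members meet $\Gamma$ only at their endpoints. So deforming the pieces within their families does not change $\omega$ at marks other than junctions.

(c) Let $0\le t_0\le t(m)$, and let $A'$ be the action between the first and last points of the polygon at level $t_0$. Replace this portion by one bounded step, translating the rest by a suitable $v$. By \eqref{eq:diam} we can take $R,|v|\le C(A'+1)$, and $|c\cdot v|\le C$. At most $C(A'+1)$ pieces are lost. By \eqref{eq:surg}, $J$ changes by at most $-A'+C+C\beta(A'+1)$. So for small $\beta$ the portion has bounded action, hence bounded diameter.

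Now let $x$ precede $y$, with $t(x)>t(y)$. Both lie in the portion associated with a level $t_0\in[0,t(m)]$ nearest to the interval $[t(y),t(x)]$. This proves (c).
\end{proof}

\begin{lemm}\label{lem:three}
There is $\beta>0$ such that, for all $\eps\le\beta$ and all data, every minimizer has at most three pieces.
\end{lemm}
\begin{proof}
Otherwise, along a sequence $\beta\to0$, there are minimizers with four consecutive pieces, in families $K^1,\dots,K^4$. These families slide. We can assume that each $\Out(K^i)$ and each $\In(K^i)$ converges to an essential continuum.

The limits of the $\Out(K^i)$ lie in $X(c)$. If not, take $x,\gamma,v,\eta$ as in \eqref{eq:better}. By Lemma~\ref{lem:struct}(b) we can assume that the piece begins close to $x$. Replace its beginning by $\gamma-v$ and translate the rest of the route by $-v$. This lowers $A-c\cdot m$ by at least $\eta$. By Lemma~\ref{lem:struct}(c) and \eqref{eq:surg}, the other terms of $J$ increase by $O(\beta)$, a contradiction. The same argument at the end of a piece shows that the limits of the $\In(K^i)$ lie in $X(-c)$.

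The limits of $\In(K^i)$ and $\Out(K^{i+1})$ are compatible. If not, Lemma~\ref{lem:pass} lets us join suitable members inside the disk at their junction, saving an amount of action independent of $\beta$. We lose one piece and at most one mark, which costs $O(\beta)$.

By (R) and Lemma~\ref{lem:marg}(a), the two limits at each junction are definite and have opposite signs. So, for small $\beta$, $K^2$ and $K^3$ are consecutive edges of the graph. As the graph has two vertices, one of them is recurrent. There are finitely many recurrent edges, so along a subsequence it is a fixed edge $K$. Then $\Out(K)\subset X(c)$, contrary to (R).
\end{proof}

\subsection{Two cheap loops}

\begin{lemm}\label{lem:loops}
For every $\eta>0$ there are chains $a,b$ with the same initial site $x_0$ and excess at most $\eta$, whose polygons avoid $\Gamma$, and whose displacements $m_a,m_b\in\Gamma$ are linearly independent and have level at least $1$.
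\end{lemm}
\begin{proof}
Partition $\R^2/\Gamma$ into $M$ cells of small diameter. By Lemma~\ref{lem:block}, there is a chain of excess at most $\eta/2$ and arbitrarily large action. Its steps are bounded. By the pigeonhole principle, every stretch of action $CM$ contains a subchain of level gain at least $2$ with both ends in one cell. The displacement of this subchain is close to a nonzero lattice vector from a finite set $F$ depending only on the partition.

Choose $M+1$ such subchains very far apart. Two of them use the same cell. Let $a$ be the first of these, and let $b$ run from its end to the beginning of the second. By \eqref{eq:normal}, the direction of $b$ is as close as we wish to the irrational normal. So the lattice vector close to its displacement is not parallel to any vector of $F$. Finally, move the endpoints to lifts of one point of the cell, translate, and perturb the sites so that the polygons avoid $\Gamma$. If the cells are small, this changes the excess by less than $\eta/2$.
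\end{proof}

\subsection{Proof of Proposition~\ref{prop:smooth}}

Fix $\beta$ as in Lemma~\ref{lem:three} and a small $\theta>0$. Take $a,b$ from Lemma~\ref{lem:loops} with $\eta=\theta\beta/4$. Put $\bar m=m_a+m_b$, and choose $\eps\le\beta$ with $\eps(A(a)+A(b))\le\theta\beta/4$.

The concatenations $ab$ and $ba$ both go from $x_0$ to $x_0+\bar m$. Let $w(q)$ be the winding number around $q$ of the closed curve they form. The sum $\sum_{q\in\Gamma}w(q)$ is, up to sign, the degree of the map of tori $(s,s')\mapsto a(s)+b(s')-x_0$. It is nonzero because $m_a,m_b$ are independent. Since $w$ has finite support in $\Gamma$, we can choose $p\in\Gamma$ with $w(p)\ne0$ and $w(p-j\bar m)=0$ for all $j>0$.

For $s\in\{0,1\}^n$, consider the path that steps from $0$ to $x_0$, runs through $n$ blocks, and steps to $n\bar m$. Its $j$-th block is a translate of $ab$ or of $ba$ according to $s_j$, for $0\le j<n$. Let $I_0=\{i_0,\dots,n-i_0\}$ with $i_0$ a large constant. Let $\tau_i(s)$ be the value of $\omega(p+i\bar m)$ for this path. Changing $s_j$ changes $\tau_i$ by $\pm w(p+(i-j)\bar m)$. Hence
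\begin{equation}\label{eq:tri}
\tau_i(s)\text{ and }s_0,\dots,s_{i-1}\text{ determine }s_i\qquad(i\in I_0).
\end{equation}

With $I=I_0$ and zero offsets, this path is a marked route, and $J\le\theta\beta n$ for large $n$. For each $s$ choose a marked route that minimizes $J$ for the data $\tau(s)$. By \eqref{eq:coer}, it has $\Pi\le\theta n$ and $A=O(n)$. In particular $I\ne\emptyset$, so it has at most three pieces. These pieces are kinks. By Lemma~\ref{lem:struct}(a), $V$ is bounded below on their cores, so the cores last for a time $O(n)$.

Consider two such kinks with the same initial lattice point and cores occupying the same steps. Suppose that their orbits under $f$ are sufficiently close from just before the cores until just after them. By induction on \eqref{eq:EL}, they are then close in $\R^2$. By Lemma~\ref{lem:struct}(a), they have the same endpoint and are homotopic in the complement of any lattice point other than their endpoints. Since $\htop(f)=0$, there are only $e^{o(n)}$ possibilities, as $s$ varies, for the junctions, the endpoint and the function $\omega$ on $\Gamma$.

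The number of pairs $(I,u)$ with $\Pi\le\theta n$ is at most $e^{\kappa(\theta)n}$ for large $n$, where $\kappa(\theta)\to0$ as $\theta\to0$. Together with the junctions and $\omega$, such a pair determines $\tau_i(s)$ for all but at most $\theta n+2$ indices. By \eqref{eq:tri},
\[
2^n\le e^{o(n)}\,e^{\kappa(\theta)n}\,2^{\theta n+2}.
\]
This is false for small $\theta$ and large $n$. \qed

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:proof}

\subsection{The set $Q$ is a polygon}

By Proposition~\ref{prop:corner} and Lemma~\ref{lem:min}, every corner calibrates a family. A family is calibrated by at most two corners, since its class is normal at each of them. For a calibrated family $K$, the continua $\In(K)$ and $\Out(K)$ are essential and compatible. By Lemma~\ref{lem:marg}, all but at most eight calibrated families are therefore loops of the graph, hence recurrent. By Proposition~\ref{prop:glue}(b), there are finitely many corners.

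By Proposition~\ref{prop:smooth}, a dense set of directions consists of normals at these corners. So $Q$ is their convex hull. Being symmetric, it has $2k$ sides with $k\ge2$. We number them cyclically by $i\in\Z/2k\Z$, so that their normals satisfy $r_{i+k}=-r_i$.

By Proposition~\ref{prop:corner}, an endpoint of the $i$-th side calibrates a kink whose class has direction $r_i$. Then every point of that side calibrates it. Lemma~\ref{lem:min} gives a family $K_i$ calibrated by the whole side, and its class is a positive multiple of $r_i$. We take $K_{i+k}$ to be the reverse of $K_i$. The $2k$ essential continua
\[
X_i=\Out(K_i)=\In(K_{i+k})
\]
are pairwise disjoint. By Lemma~\ref{lem:cal}(c), $X_i$ is compatible with $X_{i+k-1}$, $X_{i+k}$ and $X_{i+k+1}$.

\subsection{The signs of the ends}

Suppose that no $K_i$ has both $\Out(K_i)$ and $\In(K_i)$ equal to strong circles.

The function $\alpha$ cannot take both signs on any $X_i$. Otherwise the three continua compatible with $X_i$ would be three distinct strong circles. So there is a unique sign $\varsigma_i=\pm1$ such that
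\[
\varsigma_i\alpha\ge0\text{ on }\Out(K_i),\qquad \varsigma_i\alpha\le0\text{ on }\In(K_i).
\]
Since $\varsigma_{i+k}=-\varsigma_i$, there is $i$ with $\varsigma_i=1$ and $\varsigma_{i+1}=-1$. Write $K=K_i$ and $K'=K_{i+1}$.

Now $\alpha\le0$ on both $\In(K)$ and $\Out(K')$. These are compatible, so $\alpha\equiv0$ on one of them. Likewise $\alpha\equiv0$ on one of $\In(K')$ and $\Out(K)$. By our assumption, $\alpha$ vanishes either on $\Out(K)\cup\Out(K')$ or on $\In(K)\cup\In(K')$. In both cases, one of the two families has $\alpha\ge0$ at both ends and the other has $\alpha\le0$ at both ends.

Since $K$ slides, there is a continuous map $s\mapsto y(s)\in K$ with $y(s+1)=\sigma^jy(s)$ and $j>0$. The site $y_0(s)$ traces a curve from $0$ to the class of $K$. It projects to a loop through $0$ in $\R^2/\Gamma$. We get a second loop from $K'$. The two families are calibrated by a common corner. By Lemma~\ref{lem:cal}(a), the loops meet only at $0$, and each passes through $0$ only at its ends.

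Near $0$, one loop lies in $\{\alpha\ge0\}$ and the other in $\{\alpha\le0\}$. Pushing the first slightly into $\{\alpha>0\}$ near $0$ makes them disjoint. But their homology classes have the independent directions $r_i$ and $r_{i+1}$, so their intersection number is not zero. This contradiction proves Theorem~\ref{thm:rigid}. \qed

\section{Final comments}

We have shown that zero entropy forces a connection between the strong curves, and that entire potentials admit no such connection. The potential was assumed entire only in order to extend $P$ to the complex plane. The proof is by contradiction and gives no explicit lower bound for the entropy.

We have not treated potentials with several global minima, a degenerate minimum or a double eigenvalue. For the Froeschl\'e map with $k_1k_2k_3\neq0$, this leaves the parameters where $k_1k_2k_3<0$ and the numbers $1/|k_j|$ satisfy the triangle inequalities. The case $d\ge3$ also remains open, since Lemma~\ref{lem:marg} and Sections~\ref{sec:cal}--\ref{sec:proof} use the topology of the plane.

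\appendix

\section{Limits of routes}\label{sec:app}

We prove Lemma~\ref{lem:split}. The active steps of $\gamma_j$ are bounded in number and in length. After passing to a subsequence, their number is constant, and the time between two consecutive ones is either constant or tends to infinity. We count this time as infinite if the steps belong to different pieces. This divides the active steps into groups.

Shift one group to time zero. Along a further subsequence, the sites converge to a path with an active step. Between consecutive groups, $\gamma_j$ stays in one disk $B+q$. So the adjacent limit paths end and begin at $q$, and the limits form a route. Statement 1 follows from Fatou's lemma. Statement 2 follows from the convergence near each group and the convexity of the disks.

In the situation of statement 3, the action of the tails of $\gamma_j$ is uniformly small. Since $V(x)$ is comparable to $|x|^2$ on $B$, the tails are uniformly small in $\ell^2$, and the convergence is strong. \qed

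The same extraction applies to chains with bounded action and bounded initial site. The only difference is that the first and last limit sequences may be finite or half-infinite.

\begin{thebibliography}{HNK99}

\bibitem[Ang92]{Ang92} S.~B. Angenent. A remark on the topological entropy and invariant circles of an area preserving twistmap. In \emph{Twist Mappings and Their Applications}, IMA Vol. Math. Appl. 44, pages 1--5. Springer, 1992.

\bibitem[BB98]{BB98} M.~Berti and P.~Bolle. Variational construction of homoclinics and chaos in presence of a saddle-saddle equilibrium. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 27:331--377, 1998.

\bibitem[Bol00]{Bol00} S.~V. Bolotin. Infinite number of homoclinic orbits to hyperbolic invariant tori of Hamiltonian systems. \emph{Regul. Chaotic Dyn.}, 5:139--156, 2000.

\bibitem[BR98]{BR98} S.~V. Bolotin and P.~H. Rabinowitz. A variational construction of chaotic trajectories for a Hamiltonian system on a torus. \emph{Boll. Unione Mat. Ital. Sez. B (8)}, 1:541--570, 1998.

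\bibitem[DR97]{DR97} A.~Delshams and R.~Ram\'{\i}rez-Ros. Melnikov potential for exact symplectic maps. \emph{Comm. Math. Phys.}, 190:213--245, 1997.

\bibitem[Fon90]{Fon90} E.~Fontich. Transversal homoclinic points of a class of conservative diffeomorphisms. \emph{J. Differential Equations}, 87:1--27, 1990.

\bibitem[Fro72]{Fro72} C.~Froeschl\'e. Numerical study of a four-dimensional mapping. \emph{Astron. Astrophys.}, 16:172--189, 1972.

\bibitem[HNK99]{HNK99} Y.~Hirata, K.~Nozaki and T.~Konishi. Exponentially small oscillation of 2-dimensional stable and unstable manifolds in 4-dimensional symplectic mappings. arXiv:chao-dyn/9901004, 1999.

\bibitem[LL12]{LL12} R.~de~la Llave and H.~E. Lomel\'{\i}. Invariant manifolds for analytic difference equations. arXiv:1205.4006, 2012.

\bibitem[MM92]{MM92} R.~S. MacKay and J.~D. Meiss. Cantori for symplectic maps near the anti-integrable limit. \emph{Nonlinearity}, 5:149--160, 1992.

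\bibitem[Oli24]{Oli24} F.~Oliveira. Positive topological entropy for the Standard Map. arXiv:2404.02209, 2024.

\bibitem[Sch13]{Sch13} J.~P. Schr\"oder. Tonelli Lagrangian systems on the 2-torus and topological entropy. arXiv:1308.6518, 2013.

\bibitem[S\'er93]{Ser93} \'E.~S\'er\'e. Looking for the Bernoulli shift. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10:561--590, 1993.

\bibitem[Sur89]{Sur89} Yu.~B. Suris. Integrable mappings of the standard type. \emph{Funct. Anal. Appl.}, 23:74--76, 1989.

\bibitem[Tab95]{Tab95} E.~Tabacman. Variational computation of homoclinic orbits for twist maps. \emph{Phys. D}, 85:548--562, 1995.

\bibitem[TS89]{TS89} D.~V. Turaev and L.~P. Shilnikov. On Hamiltonian systems with homoclinic curves of a saddle. \emph{Soviet Math. Dokl.}, 39:165--168, 1989.

\bibitem[Ush80]{Ush80} S.~Ushiki. Sur les liaisons-cols des syst\`emes dynamiques analytiques. \emph{C. R. Acad. Sci. Paris S\'er. A}, 291:447--449, 1980.

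\bibitem[Zav23]{Zav23} M.~Zavidovique. Discrete and continuous weak KAM theory: an introduction through examples and its applications to twist maps. arXiv:2308.06356, 2023.

\end{thebibliography}

\end{document}
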